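\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{remark}{\sc Remark}
\newtheorem{definition}{\sc Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Critical regularity with surface tension]
{The critical regularity for the free-boundary Navier-Stokes equations with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the three-dimensional free-boundary Navier-Stokes equations with surface tension are locally well-posed for initial velocities in the scale-invariant space $B^{1/2}_{2,1}$ and bounded domains of the scale-invariant class $B^2_{2,1}$. Neither smallness nor a boundary compatibility condition is needed. We then show that the theorem fails in $H^{1/2}$, and in $B^{1/2}_{2,r}$ for every $r>1$. On any smooth domain, a velocity that is arbitrarily small in these spaces, together with a force that is arbitrarily small in $L^1_tB^{1/2}_{2,1}$, can make the surface touch itself in an arbitrarily short time.
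\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study how rough the initial state of a viscous capillary drop may be. Given a bounded domain $\Omega_0\subset\R^3$, a velocity $u_0$ and a force $f$, one seeks domains $\Omega(t)$, a velocity $u$ and a pressure $p$ with
\begin{subequations}\label{ns}
\begin{alignat}{2}
u_t+(u\cdot\nabla)u-\nu\Delta u+\nabla p&=f&\quad&\text{in }\Omega(t),\\
\dv u&=0&&\text{in }\Omega(t),\\
\nu\Def u\,n-pn&=\sigma Hn&&\text{on }\partial\Omega(t),\\
\Omega(0)=\Omega_0,\qquad u(0)&=u_0,
\end{alignat}
\end{subequations}
where $\partial\Omega(t)$ moves with normal velocity $u\cdot n$. Here $\nu,\sigma>0$, $\Def u=\nabla u+(\nabla u)^T$, $n$ is the outward unit normal, and $H$ is the sum of the principal curvatures, negative on a sphere.

Solonnikov \cite{Sol} solved (\ref{ns}) in the spaces $W_2^{2+l,1+l/2}$, $\frac12<l<1$, for which $u_0\in H^{1+l}$. Coutand and Shkoller \cite{CS} used energy methods to treat smooth domains and $u_0\in H^2$ with $[\Def u_0\,n]_{\tan}=0$. Their uniqueness statement assumes that $f$, $\nabla f$ and $f_t$ are Lipschitz in space. The $L^p$ theory was developed by Shibata and Shimizu \cite{SS,Sh} and, for two fluids, by Pr\"uss and Simonett \cite{PS}. All of these results ask for more than one derivative of $u_0$. In two dimensions, Cheng, Lin and Su \cite{CLS} removed the compatibility condition. For comparison, the theorem of Fujita and Kato \cite{FK} on a fixed domain needs only $u_0\in H^{1/2}$.

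Scale-invariant Besov spaces have been reached when $\sigma=0$ and the fluid fills a half-space, or nearly so. This is the work of Danchin, Hieber, Mucha and Tolksdorf \cite{DHMT}, Ogawa and Shimizu \cite{OS}, and Shibata and Watanabe \cite{SW}. It relies on maximal $L^1$ regularity and, at the critical exponent, concerns small data. A study of the case $\sigma>0$ is announced in \cite{SW}, but we know of no scale-invariant result in that case.

Our first theorem gives local well-posedness for large data $u_0\in B^{1/2}_{2,1}$ and $\partial\Omega_0\in B^2_{2,1}$. Like \cite{DHMT}, we use the $L^1$ theory of Da Prato and Grisvard \cite{DG}. Like \cite{Sol,CS}, we work in Lagrangian variables and split the stress condition into its normal and tangential parts. The curvature is made an independent unknown, and an explicit lifting reduces the linear problem to two self-adjoint evolution equations.

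Our second theorem shows that this result does not extend to the Fujita-Kato space, because small data can cause an immediate splash. Splash singularities for viscous fluids were constructed in \cite{CCFGG,CS2}, and with surface tension by Giga and Gu \cite{GG}, starting from domains that almost touch themselves. Here the initial domain is fixed and may be a ball. The construction uses three known ideas: exact planar Stokes flows given by rational conformal maps \cite{Ri,HR}; a large deformation accumulated over many scales, as in Bourgain and Li \cite{BL}; and the use of the force to absorb a residual, as in \cite{ABC}.

\section{The basic scaling law}

If $(u,p,\Omega(t))$ solves (\ref{ns}), then so does
\begin{equation}\label{scaling}
\lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x),\qquad
\lambda^{-2}p(\lambda^{-2}t,\lambda^{-1}x),\qquad
\lambda\Omega(\lambda^{-2}t),
\end{equation}
with force $\lambda^{-3}f(\lambda^{-2}t,\lambda^{-1}x)$ and surface tension $\sigma/\lambda$. The norms of $u_0$ in $\dot B^{1/2}_{2,r}$, of $f$ in $L^1_t\dot B^{1/2}_{2,r}$, and of the surface in $\dot B^2_{2,r}$ are invariant. Only for $r=1$ do they control the total strain $\int\|\nabla u\|_{L^\infty}dt$. We shall see that an uncontrolled strain can fold the surface before surface tension has time to act.

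\section{Lagrangian formulation of the problem}

Let $\Omega$ be a smooth bounded reference domain with boundary $\Gamma$ and outward unit normal $N$, and put $\Pi=I-N\otimes N$. Let $\Omega_0=\eta_0(\Omega)$ and $v_0=u_0\circ\eta_0$. With $\eta=\eta_0+\int_0^tv\,dt'$, $v=u\circ\eta$ and $q=p\circ\eta$, set
\[
a=(\nabla\eta)^{-1},\quad A=(\det\nabla\eta)\,a,\quad n=\frac{a^TN}{|a^TN|},\quad D_\eta v=\nabla v\,a+(\nabla v\,a)^T .
\]
We write $A_0=A|_{t=0}$. The curvature is $H(\eta)=\mathfrak g^{\alpha\beta}\,n\cdot\eta_{,\alpha\beta}$, where $\mathfrak g$ is the metric induced by $\eta$ on $\Gamma$. By the Piola identity $A^k_{i,k}=0$, problem (\ref{ns}) becomes
\begin{subequations}\label{nsl}
\begin{alignat}{2}
v_t-\nu a^j_l(a^k_lv_{,k})_{,j}+a^T\nabla q&=f\circ\eta&\quad&\text{in }(0,T)\times\Omega,\\
\dv(Av)&=0&&\text{in }(0,T)\times\Omega,\\
\nu D_\eta v\,n-qn&=\sigma H(\eta)n&&\text{on }(0,T)\times\Gamma,\label{nsl.c}\\
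v(0)&=v_0&&\text{in }\Omega.
\end{alignat}
\end{subequations}

\section{Notation and preliminaries}\label{prelim}

A family of bounded domains is \emph{uniformly smooth} if there are $r_0>0$ and $C_1,C_2,\dots$ such that, in each ball of radius $r_0$ centered on its boundary, each domain is a rotated subgraph of a function whose $C^m$ norm is at most $C_m$ for every $m$.

In the estimates of Sections \ref{prelim}--\ref{fixedpoint}, $\Omega$ ranges over such a family, $T\le1$, and
\[
-\tfrac12<s\le\tfrac12 .
\]
\emph{Unless otherwise indicated, constants depend only on $\nu$, $s$, $r_0$ and the $C_m$, and not on $T$ or the size of $\Omega$.} The extension, trace, Korn and elliptic estimates that we quote have this uniformity. In Sobolev spaces they are sums of local estimates over a cover of bounded overlap, and their Besov versions follow by real interpolation.

We write $B^r=B^r_{2,1}(\Omega)$ and $B^r_\Gamma=B^r_{2,1}(\Gamma)$, and let $\mathsf E$ be a universal extension operator from $\Omega$ to $\R^3$. We use the following standard facts \cite{BCD,Tr}. First,
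\begin{equation}\label{interp}
B^s=(H^1(\Omega)',H^1(\Omega))_{(1+s)/2,1}.
\end{equation}
The trace maps $B^{r+1/2}$ to $B^r_\Gamma$ for $r>0$. In dimension $m=2,3$,
\begin{equation}\label{product}
B^{r}_{2,1}\cdot B^{r'}_{2,1}\subset B^{r+r'-m/2}_{2,1}
\qquad\text{if }r,r'\le m/2\text{ and }r+r'>0 .
\end{equation}
Smooth functions vanishing at the origin act on the algebra $B^{m/2}_{2,1}\subset L^\infty$.

For a Banach space $E$, let $L^1E=L^1(0,T;E)$ and $\W E=W^{1,1}(0,T;E)$, with $\|w\|_{\W E}=\|w(0)\|_E+\|w_t\|_{L^1E}$. Set $X^s=L^1B^{s+2}\cap\W B^s$. By interpolation,
\begin{equation}\label{lower}
\|v\|_{L^1B^{s+1}}\lesssim T^{1/2}\|v\|_{X^s}.
\end{equation}

Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $d$ be a smooth function, bounded with all its derivatives, which equals the signed distance to $\Gamma$ in a collar of width $2r_1$ and is at most $-2r_1$ in the rest of $\Omega$. Thus $\nabla d=N$ on $\Gamma$. Let $\varpi$ be the nearest-point projection onto $\Gamma$.

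The first lemma is the self-adjoint case of \cite{DG}.

\begin{lemma}\label{spectral}
Let $\mathcal A$ be a positive definite self-adjoint operator, and let $E_\theta$ be the completion for the norm $\sum_j2^{j\theta}\|1_{[2^j,2^{j+1})}(\mathcal A)w\|$. For $\mu>0$, the solution of $w_t+\mu\mathcal Aw=F$ satisfies
\[
\|w\|_{\W E_\theta}+\mu\|\mathcal Aw\|_{L^1E_\theta}\le C\big(\|w(0)\|_{E_\theta}+\|F\|_{L^1E_\theta}\big),
\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
On the $j$th spectral block, $\int_0^\infty\|\mu\mathcal Ae^{-t\mu\mathcal A}\|\,dt\le2$. Apply Duhamel's formula and sum over $j$.
\end{proof}

The $E_\theta$ are the real interpolation spaces, with second index $1$, of the scale of powers of $\mathcal A$.

To describe boundary data, put $M_jg(t)=4^j\int_0^te^{-4^j(t-t')}g(t')\,dt'$ and
\[
\|g\|_{Y^s}=\|g\|_{L^1B_\Gamma^{s+1/2}}+\sum_{j\ge0}2^{j(s+1/2)}\|(1-M_j)g\|_{L^1L^2(\Gamma)} .
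\]
Directly from the definition,
\begin{equation}\label{Mj}
\|M_jg\|_{\W L^2}=4^j\|(1-M_j)g\|_{L^1L^2}\le\min\big(2\cdot4^j\|g\|_{L^1L^2},\ \|g\|_{\W L^2}\big).
\end{equation}
In particular,
\begin{equation}\label{Ysmall}
\|g\|_{Y^s}\lesssim T^{1/2}\|g\|_{\W B_\Gamma^{s+1/2}} .
\end{equation}

\begin{lemma}\label{trace}
We have $\|\nabla v\|_{Y^s}\lesssim\|v\|_{X^s}$. If $(\alpha,\beta)$ is $(\frac12,s)$ or $(s,\frac12)$, then
\[
\|m\nabla v\|_{Y^s}\lesssim\|m\|_{\W B_\Gamma^{\alpha+1/2}}\|v\|_{X^\beta}.
\]
\end{lemma}
\begin{proof}
The first part of the $Y^s$ norm is bounded by (\ref{product}) and the trace theorem.

For the second part, let $v_k$ be the Littlewood-Paley pieces of $\mathsf Ev$. Define $p,p'$ by $\frac2p=\alpha+\frac12$ and $\frac1p+\frac1{p'}=\frac12$. Then $B_\Gamma^{\alpha+1/2}\subset L^{p'}(\Gamma)$. The trace and Bernstein inequalities give $\|\nabla v_k\|_{L^p(\Gamma)}\lesssim2^{k(2-\alpha)}\|v_k\|_{L^2}$. Hence
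\[
\|m\nabla v_k\|_{L^1L^2(\Gamma)}+4^{-k}\|m\nabla v_k\|_{\W L^2(\Gamma)}\lesssim2^{-k(s+1/2)}c_k\|m\|_{\W L^{p'}},
\]
with $\sum c_k\lesssim\|v\|_{X^\beta}$. We conclude by (\ref{Mj}), since $\sum_j2^{j(s+1/2)}\min(1,4^{k-j})\lesssim2^{k(s+1/2)}$. The first assertion is the case $m=1$, $p'=\infty$.
\end{proof}

For a vector field $\mathsf t$ on $\Gamma$ define
\begin{equation}\label{curl}
\mathcal Z_j\mathsf t=\operatorname{curl}\Big(\tfrac12d^2\,\chi(2^j|d|/r_1)\,(\mathsf t\times N)\circ\varpi\Big).
\end{equation}
This field is divergence-free and vanishes on $\Gamma$, where its gradient is $(\Pi\mathsf t)\otimes N$. Therefore $\Def(\mathcal Z_j\mathsf t)N=\Pi\mathsf t$.

\begin{lemma}\label{lift}
There is a linear map $g\mapsto z$, independent of $s$, such that $\dv z=0$, $z(0)=0$, $\Def z\,N=\Pi g$, and $\|z\|_{X^s}\lesssim\|g\|_{Y^s}$.
\end{lemma}
\begin{proof}
Let $S_j$ be the spectral projection of $1-\Delta_\Gamma$ on $[1,4^j]$. Put $g_j=S_jM_jg-S_{j-1}M_{j-1}g$ for $j\ge1$, and $g_0=S_0M_0g$. Let
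\[
\epsilon_j=\|(1-S_j)g\|_{L^1L^2}+\|(1-M_j)g\|_{L^1L^2},\qquad\epsilon_{-1}=\|g\|_{L^1L^2}.
\]
Then $\sum2^{j(s+1/2)}\epsilon_j\lesssim\|g\|_{Y^s}$ and $g=\sum g_j$. By (\ref{Mj}),
\[
\|g_j\|_{L^1L^2}+4^{-j}\|g_j\|_{\W L^2}\lesssim\epsilon_j+\epsilon_{j-1}.
\]
Since $g_j=S_jg_j$, the vector potential of $\mathcal Z_jg_j$ has $H^m$ norm $\lesssim2^{j(m-5/2)}\|g_j\|_{L^2}$ for $0\le m\le4$. Thus $\|\mathcal Z_jg_j\|_{B^r}\lesssim2^{j(r-3/2)}\|g_j\|_{L^2}$ for $r=s$ and $r=s+2$. Take $z=\sum\mathcal Z_jg_j$.
\end{proof}

\section{The main theorems}

\begin{definition}
A solution of (\ref{nsl}) on $[0,T]$ is a pair $v\in X^{1/2}$, $q\in L^1B^{3/2}$ satisfying (\ref{nsl}), such that $\eta(t)$ is a $C^1$ embedding of $\overline\Omega$ for every $t\in[0,T]$.
\end{definition}

\begin{theorem}\label{main}
Let $\nu,\sigma>0$. Suppose that $\eta_0\in B^{5/2}_{2,1}(\Omega)$ is a $C^1$ embedding of $\overline\Omega$, that $v_0\in B^{1/2}_{2,1}(\Omega)$ satisfies $\dv(A_0v_0)=0$, and that $f\in L^1(0,1;B^{1/2}_{2,1}(\R^3))$.

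{\it Existence.} There is $T>0$ such that (\ref{nsl}) has a solution on $[0,T]$. The same $T$ serves for all such data in a neighborhood of $(\eta_0,v_0,f)$. Moreover, $\eta\in C([0,T];B^{5/2})$ and $H(\eta)\in C([0,T];B^0_\Gamma)\cap L^1B^1_\Gamma$.

{\it Uniqueness.} If $f\in L^1(0,1;H^r(\R^3))$ for some $r>\frac12$, then two solutions with the same data agree as long as both exist. For small $T$, the solution depends continuously on $(\eta_0,v_0)$.
\end{theorem}

The hypotheses say that $\partial\Omega_0$ is of class $B^2_{2,1}$ and that $u_0\in B^{1/2}_{2,1}(\Omega_0)$ is divergence-free.

\begin{theorem}\label{sharp}
Let $\Omega=\Omega_0$ be any smooth bounded domain, $\eta_0=\Id$, and $\nu,\sigma>0$. For every $r>1$ and $\varepsilon>0$ there are $T\in(0,\varepsilon)$, a divergence-free $u_0\in C^\infty(\overline\Omega_0)$, and a bounded force $f\in C^\infty([0,T)\times\R^3)$ with bounded support, such that
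\[
\|u_0\|_{B^{1/2}_{2,r}(\Omega_0)}+\|f\|_{L^1(0,T;B^{1/2}_{2,1}(\R^3))}<\varepsilon
\]
and the following holds. The unique solution of (\ref{nsl}) exists on $[0,T']$ for all $T'<T$ and extends smoothly to $[0,T]\times\overline\Omega_0$, but $\eta(T)$ maps two distinct boundary points to the same point. In particular, there is no solution on $[0,T]$.
\end{theorem}

\begin{remark}
It follows that the existence statement of Theorem \ref{main}, with its locally uniform time, holds for velocities in $H^s$ if and only if $s>\frac12$. It holds in $B^{1/2}_{2,r}$ if and only if $r=1$. It fails in $L^3$, since $H^{1/2}\subset L^3$.
\end{remark}

\begin{remark}
The solutions of \cite[Theorem 5.1]{CS} belong to our class, and the forces there lie in $L^2_tH^1$. Those solutions are therefore unique without the Lipschitz hypothesis on $f$.
\end{remark}

\begin{remark}
Two questions are not settled here. The force in Theorem \ref{sharp} is small in the very space allowed by Theorem \ref{main}, but it is not zero, and we do not prove the analogous statement for $f=0$. We also do not prove uniqueness for forces that are merely in $L^1_tB^{1/2}_{2,1}$.
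\end{remark}

\section{The basic linear problem}

For the unknown $U=(v,q,\kappa)$ and data $D=(F,R,g,h,k,\kappa_0)$, consider
\begin{subequations}\label{linear}
\begin{alignat}{2}
v_t-\nu\Delta v+\nabla q=F,\qquad\dv v&=\dv R&\quad&\text{in }(0,T)\times\Omega,\label{linear.a}\\
\Pi\Def v\,N=\Pi g,\qquad\nu N\cdot\Def v\,N-q&=\sigma\kappa+h&&\text{on }(0,T)\times\Gamma,\label{linear.b}\\
\kappa_t+(1-\Delta_\Gamma)(v\cdot N)&=k&&\text{on }(0,T)\times\Gamma,\label{linear.c}\\
v(0)=R(0),\qquad\kappa(0)&=\kappa_0.
\end{alignat}
\end{subequations}
We use the norms
\begin{align*}
\|U\|_s={}&\|v\|_{X^s}+\|\nabla q\|_{L^1B^s}+\|q\|_{L^1B_\Gamma^{s+1/2}}
+\|\kappa\|_{\W B_\Gamma^{s-1/2}}+\sigma\|\kappa\|_{L^1B_\Gamma^{s+1/2}},\\
\|D\|_s={}&\|F\|_{L^1B^s}+\|R\|_{\W B^s}+\|\dv R\|_{L^1B^{s+1}}+\|g\|_{Y^s}\\
&+\|h\|_{L^1B_\Gamma^{s+1/2}}+\|k\|_{L^1B_\Gamma^{s-1/2}}+\|\kappa_0\|_{B_\Gamma^{s-1/2}} .
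\end{align*}

\begin{theorem}\label{thmlin}
There is $\sigma_0>0$ such that, if $0<\sigma\le\sigma_0$ and $\|D\|_{1/2}<\infty$, then (\ref{linear}) has a unique solution with $\|U\|_{1/2}<\infty$. It satisfies
\[
\|U\|_{1/2}\lesssim\|D\|_{1/2},\qquad\|U\|_s\lesssim\|D\|_s .
\]
\end{theorem}

The restriction on $\sigma$ will be removed by the scaling (\ref{scaling}).

\section{Proof of Theorem \ref{thmlin}}

The constructions below do not depend on $s$, so it suffices to estimate them for a general $s\in(-\frac12,\frac12]$.

\subsection{The problem without surface tension}\label{notension}
We first solve (\ref{linear.a})--(\ref{linear.b}) with $\kappa=0$ and $v(0)=R(0)$.

\smallskip\noindent{\bf 1. The divergence.}
Let $\mathbb Q$ be the orthogonal projection of $L^2$ onto $\nabla H^1_0$, and let $\mathbb P=I-\mathbb Q$. Thus $\mathbb QR=\nabla\psi$, where $\Delta\psi=\dv R$ and $\psi|_\Gamma=0$. By elliptic regularity $\mathbb Q$ is bounded on $H^1$. By symmetry it is bounded on $(H^1)'$, and by (\ref{interp}) on $B^s$. Moreover,
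\begin{equation}\label{QR}
\|\mathbb QR\|_{B^{s+2}}\lesssim\|\dv R\|_{B^{s+1}}+\|R\|_{B^s}.
\end{equation}
To see this with a uniform constant, write $\psi=\psi_1+\psi_2$, where $(\Delta-1)\psi_1=\dv R$ and $\Delta\psi_2=-\psi_1$, both with zero boundary values. Then $\|\psi_1\|_{B^{s+3}}\lesssim\|\dv R\|_{B^{s+1}}$ and $\|\nabla\psi_2\|_{H^3}\lesssim\|\psi_1\|_{H^2}+\|\nabla\psi_2\|_{L^2}$. Interpolating between $H^3$ and $B^s$, we may replace the last term by $\|\nabla\psi_2\|_{B^s}$, and (\ref{QR}) follows.

Hence $z_1=\mathbb QR$ satisfies $\|z_1\|_{X^s}\lesssim\|D\|_s$.

\smallskip\noindent{\bf 2. The boundary data.}
Let $z_2$ be the lift of $g-\Def z_1\,N$ given by Lemma \ref{lift}. By Lemma \ref{trace}, $\|z_2\|_{X^s}\lesssim\|D\|_s$. Let $q_1$ solve $\Delta q_1=q_1$ with boundary values $\nu N\cdot\Def(z_1+z_2)N-h$. Then $\|q_1\|_{L^1B^{s+1}}\lesssim\|D\|_s$.

The pair $w=v-z_1-z_2$, $\pi=q-q_1$ must solve
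\begin{equation}\label{homog}
w_t-\nu\Delta w+\nabla\pi=F',\quad\dv w=0,\quad(\nu\Def w-\pi I)N=0,\quad w(0)=\mathbb PR(0),
\end{equation}
where $\|F'\|_{L^1B^s}\lesssim\|D\|_s$. Since $\mathbb QF'$ is the gradient of a function vanishing on $\Gamma$, it can be absorbed into $\pi$.

\smallskip\noindent{\bf 3. The Stokes operator.}
Let $\mathcal A$ be the self-adjoint operator on $\mathbb PL^2$ defined by the form $\frac\nu2(\Def w,\Def\phi)+(w,\phi)$ on $\mathbb PH^1$. By Korn's inequality, $D(\mathcal A^{1/2})=\mathbb PH^1$ with equivalent norms. By (\ref{interp}), $E_{s/2}=\mathbb PB^s$.

For $w\in D(\mathcal A)$ there is a pressure $\pi$ such that $\mathcal Aw=w-\nu\Delta w+\nabla\pi$ and $(\nu\Def w-\pi I)N=0$. The regularity theory for this stationary problem \cite{SoSc} gives
\[
\|w\|_{H^3}\lesssim\|\mathcal Aw\|_{H^1}.
\]
The constant is uniform. Indeed, interior estimates involve only $\nabla\pi$. In a boundary ball, $\pi$ itself is controlled locally, because test functions need not vanish on $\Gamma$ and so can have arbitrary divergence.

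Interpolating with $\mathcal A^{-1}\mathbb P:(H^1)'\to H^1$, we get $\|w\|_{B^{s+2}}\lesssim\|\mathcal Aw\|_{B^s}$. Problem (\ref{homog}) is $w_t+\mathcal Aw=w+\mathbb PF'$. Lemma \ref{spectral}, applied to $e^{-t}w$, gives a solution with $\|w\|_{X^s}\lesssim\|D\|_s$. The equations then bound $\nabla q$ and $q|_\Gamma$. Uniqueness follows from the energy identity.

\subsection{The response to a normal load}
Given $\kappa$ on $\Gamma$, let $\phi$ solve $\Delta\phi=\phi$ in $\Omega$ with $2\nu\partial_N\phi=\kappa$. Then $\|\phi\|_{B^r}\lesssim\|\kappa\|_{B_\Gamma^{r-3/2}}$ for $r>0$. Following the classical Papkovich-Neuber formula for a half-space, set
\[
z=\phi\nabla d-d\nabla\phi,\qquad\pi=-2\nu\nabla d\cdot\nabla\phi .
\]
Then $\Def z=2\phi\nabla^2d-2d\nabla^2\phi$ and $\dv z=(\Delta d-d)\phi$. Since $\nabla^2d\,N=0$ on $\Gamma$, we have
\begin{equation}\label{zbdry}
z\cdot N=\phi,\qquad\Def z\,N=0,\qquad-\pi=\kappa\qquad\text{on }\Gamma .
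\end{equation}
In $\nu\Delta z-\nabla\pi$ the terms $\nabla^2\phi\,\nabla d$ cancel. As $\Delta\phi=\phi$, what remains is of first order in $\phi$. Consequently,
\begin{equation}\label{zlow}
\|z\|_{\W B^s}+\|\dv z\|_{L^1B^{s+1}}+\|\nu\Delta z-\nabla\pi\|_{L^1B^s}\lesssim\|\kappa\|_{\W B_\Gamma^{s-1/2}} .
\end{equation}
The field $d\nabla\phi$ vanishes on $\Gamma$, and its Laplacian is of second order in $\phi$. Regularity for the Dirichlet problem therefore gives
\begin{equation}\label{zhigh}
\|z\|_{B^{s+2}}+\|\pi\|_{B^{s+1}}\lesssim\|\kappa\|_{B_\Gamma^{s+1/2}} .
\end{equation}

The Neumann-to-Dirichlet map $\mathcal T\kappa=\phi|_\Gamma$ is symmetric and positive, and it is an isomorphism $H^r(\Gamma)\to H^{r+1}(\Gamma)$ for every $r$. Give $H^{-1/2}(\Gamma)$ the equivalent inner product $\langle\mathcal T\cdot,\cdot\rangle$. Then $\mathcal L=(1-\Delta_\Gamma)\mathcal T$ is self-adjoint and positive definite, and it is an isomorphism $H^{r+1}(\Gamma)\to H^r(\Gamma)$ for every $r$. For this operator, $E_\theta=B_\Gamma^{\theta-1/2}$.

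\subsection{The coupled problem}
Write $v=\sigma z+w$ and $q=\sigma\pi+q'$. By (\ref{zbdry}), problem (\ref{linear}) is equivalent to the following two requirements. The pair $(w,q')$ solves the problem of Section \ref{notension} with data
\[
F-\sigma(z_t-\nu\Delta z+\nabla\pi),\qquad R-\sigma z,\qquad g,\qquad h,
\]
and $\kappa$ solves
\[
\kappa_t+\sigma\mathcal L\kappa=k-(1-\Delta_\Gamma)(w\cdot N),\qquad\kappa(0)=\kappa_0 .
\]
By (\ref{zlow}) and Lemma \ref{spectral}, these two problems give
\begin{align*}
\|w\|_{X^s}&\lesssim\|D\|_s+\sigma\|\kappa\|_{\W B_\Gamma^{s-1/2}},\\
\|\kappa\|_{\W B_\Gamma^{s-1/2}}+\sigma\|\kappa\|_{L^1B_\Gamma^{s+1/2}}&\lesssim\|D\|_s+\|w\|_{X^s}.
\end{align*}
For small $\sigma$, solving them in succession is a contraction on $\W B^0_\Gamma$, and the two inequalities close. Together with (\ref{zhigh}) and the equations for $q$, this proves the theorem. \qed

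\section{The fixed-point scheme for the nonlinear problem}\label{fixedpoint}

Let $0<\delta\ll\varepsilon\ll1$ be constants depending only on the quantities listed in Section \ref{prelim}. Suppose that $\sigma\le\sigma_0$ and that, for some $\bar v\in C^\infty(\overline\Omega)$,
\begin{equation}\label{close}
\|\eta_0-\Id\|_{B^{5/2}}+\|v_0-\bar v\|_{B^{1/2}}\le\delta .
\end{equation}
The field $\bar v$ may be large. We write $o(1)$ for a quantity that tends to $0$ with $T$, at a rate depending on $\Omega$ and $\bar v$. Put $\bar U=(\bar v,0,H(\Id))$ and
\[
\mathcal C_T=\{U:\ v(0)=v_0,\ \|U-\bar U\|_{1/2}\le\varepsilon\}.
\]
This set is complete. It is not empty, since it contains $\bar U+(e^{t\Delta}\mathsf E(v_0-\bar v),0,0)$.

We first replace $f\circ\eta$ by a given function $F_0$. For $U\in\mathcal C_T$, define $D(U)$ by $\kappa_0=H(\eta_0)$ and
\begin{align*}
F&=F_0+\nu\big(a^j_l(a^k_lv_{,k})_{,j}-\Delta v\big)+(I-a^T)\nabla q,\\
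R&=(I-A)v+A_0v_0,\\
g&=\Pi\Def v\,N-(I-n\otimes n)D_\eta v\,n,\\
h&=\nu\,(N\cdot\Def v\,N-n\cdot D_\eta v\,n),\\
k&=\partial_tH(\eta)+(1-\Delta_\Gamma)(v\cdot N).
\end{align*}
Since $n\cdot N>0$, the projection $\Pi$ is injective on $n^\perp$. Hence $U$ solves (\ref{linear}) with data $D(U)$ if and only if $\kappa=H(\eta)$ and $(v,q)$ solves (\ref{nsl}) with $F_0$ in place of $f\circ\eta$. Let $\bar D$ be the time-independent data, with $R=\bar v$ and $g=\Def\bar v\,N$, for which $\bar U$ solves (\ref{linear}).

\begin{lemma}\label{estimates}
For $U\in\mathcal C_T$,
\[
\|D(U)-\bar D\|_{1/2}\le C(\delta+\varepsilon^2)+\|F_0\|_{L^1B^{1/2}}+o(1).
\]
Let $[\,\cdot\,]$ denote the difference between two such states, whose data satisfy (\ref{close}) with the same $\bar v$. Then, for small $T$,
\[
\|[D]\|_s\le(C\varepsilon+o(1))\|[U]\|_s+C\|[\eta_0]\|_{B^{s+2}}+C\|[v_0]\|_{B^s}+\|[F_0]\|_{L^1B^s}.
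\]
\end{lemma}
\begin{proof}
Put $\xi=\eta-\Id$. Let $e$ stand for any smooth function of $(x,\nabla\xi)$, and $c$ for any such function that vanishes when $\nabla\xi=0$. Using the Piola identity and $\dv(A_0v_0)=0$, we find
\begin{gather*}
F-F_0=c\nabla^2v+e\nabla^2\xi\,\nabla v+c\nabla q,\qquad R(0)=v_0,\qquad R_t=cv_t+e\nabla v\,v,\\
\dv R,\ g,\ h=c\nabla v,\qquad
k=c\nabla_\Gamma^2v+e\nabla_\Gamma^2\xi\,\nabla_\Gamma v+e\nabla_\Gamma v+ev .
\end{gather*}
The formula for $k$ holds because the top-order part of $\partial_tH(\eta)$ at $\xi=0$ is $N\cdot\Delta_\Gamma v$.

For small $T$,
\[
\|\xi\|_{\W B^{5/2}}+\|v\|_{L^1B^{5/2}}+\|v-\bar v\|_{X^{1/2}}+\|\nabla q\|_{L^1B^{1/2}}\lesssim\varepsilon .
\]
Hence $c=O(\varepsilon)$ in $\W B^{3/2}$ and in $\W B^1_\Gamma$. Each $e$ is the sum of such a $c$ and a smooth function with bounded derivatives. By (\ref{product}),
\[
\|[e]\|_{\W B^{s+1}}+\|[e]\|_{\W B_\Gamma^{s+1/2}}\lesssim\|[\xi]\|_{\W B^{s+2}}\lesssim\|[\eta_0]\|_{B^{s+2}}+\|[v]\|_{X^s}.
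\]

Expand each difference so that the bracket falls on one factor at a time.

\smallskip\noindent{\bf 1. $F$ and $R_t$.}
These are estimated in $L^1B^s$ by $B^{3/2}\cdot B^s\subset B^s$ and $B^{s+1}\cdot B^{1/2}\subset B^s$. Each term contains a factor of size $O(\varepsilon)$, except when the undifferentiated $v$ in $e\nabla v\,v$ carries no bracket. In that case write $v=(v-\bar v)+\bar v$. The first part is $O(\varepsilon)$ in $L^\infty B^{1/2}$. The second part contributes at most
\[
C_{\bar v}\big(\|[v]\|_{L^1B^{s+1}}+\|[\xi]\|_{\W B^{s+2}}\|v\|_{L^1B^{3/2}}\big),
\]
and (\ref{lower}) supplies a factor $o(1)$.

\smallskip\noindent{\bf 2. $\dv R$, $h$ and $g$.}
For $\dv R$ use $B^{3/2}\cdot B^{s+1}\subset B^{s+1}$, and for $h$ use its trace. For $g$ write
\[
[g]=c\nabla[v]+[c]\nabla(v-\bar v)+[c]\nabla\bar v .
\]
Lemma \ref{trace} bounds the first two terms, with a factor $O(\varepsilon)$. The third has a factor $o(1)$ by (\ref{Ysmall}).

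\smallskip\noindent{\bf 3. $k$ and $\kappa_0$.}
Use $B^1_\Gamma\cdot B^{s-1/2}_\Gamma\subset B^{s-1/2}_\Gamma$ and $B^{s+1/2}_\Gamma\cdot B^0_\Gamma\subset B^{s-1/2}_\Gamma$, which hold because $s>-\frac12$. The first two terms of $k$ carry a factor $O(\varepsilon)$. The last two carry a factor $o(1)$, by (\ref{lower}). The same products give $\|[\kappa_0]\|_{B_\Gamma^{s-1/2}}\lesssim\|[\eta_0]\|_{B^{s+2}}$.

\smallskip
This proves the second inequality. The first follows from the same estimates with $s=\frac12$ and no brackets. Indeed, $R(0)-\bar v$ and $\kappa_0-H(\Id)$ are $O(\delta)$, while the contributions of $\bar D$ to $F$, $\dv R$, $g$, $h$ and $k$ are $o(1)$.
\end{proof}

Choose $\varepsilon$, then $\delta$, then $T$ small. By Theorem \ref{thmlin} and Lemma \ref{estimates}, whenever $\|F_0\|_{L^1B^{1/2}}\le\delta$, the map sending $U$ to the solution of (\ref{linear}) with data $D(U)$ is a contraction of $\mathcal C_T$. Its fixed point $U(F_0)$ satisfies
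\begin{equation}\label{lip}
\|[U]\|_s\lesssim\|[\eta_0]\|_{B^{s+2}}+\|[v_0]\|_{B^s}+\|[F_0]\|_{L^1B^s},
\end{equation}
both for the chosen $s$ and for $s=\frac12$.

\section{Proof of Theorem \ref{main}}

\subsection{Reduction to (\ref{close})}
Let $\Psi=\mathsf E\eta_0$, and let $\Psi_\lambda$ be its smooth truncation to frequencies $\lesssim\lambda$. As $\lambda\to\infty$, $\Psi_\lambda\to\Psi$ in $C^1$. The maps $y\mapsto\lambda\Psi_\lambda(y/\lambda)$ are therefore uniformly bi-Lipschitz on a neighborhood of $\lambda\overline\Omega$ of width comparable to $\lambda$. By Bernstein's inequality, their derivatives of each positive order are uniformly bounded. Thus the domains $\Omega_\lambda=\lambda\Psi_\lambda(\Omega)$ form a uniformly smooth family for large $\lambda$. This family fixes $\sigma_0$, $\varepsilon$ and $\delta$.

Apply (\ref{scaling}) and use $\Omega_\lambda$ as the reference domain. The new initial embedding is $\tilde\eta_0=\lambda\Psi\circ\Psi_\lambda^{-1}(\cdot/\lambda)$. Since the norm of $\dot B^{5/2}_{2,1}$ is invariant under $\Psi\mapsto\lambda\Psi(\cdot/\lambda)$,
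\[
\|\tilde\eta_0-\Id\|_{B^{5/2}_{2,1}(\Omega_\lambda)}\lesssim\sum_{2^j\gtrsim\lambda}2^{5j/2}\|\Delta_j\Psi\|_{L^2}\longrightarrow0,
\]
where $\Delta_j$ are the Littlewood-Paley projections. Fix $\lambda$ so that this is below $\delta/4$ and $\sigma/\lambda\le\sigma_0$. Then choose a smooth $\bar v$ within $\delta/4$ of the new initial velocity. Now (\ref{close}) holds for all data in a neighborhood of the given data. We return to the original notation.

\subsection{Existence}
For $U\in\mathcal C_T$, the map $\Id+\mathsf E\xi$ is a $C^1$ diffeomorphism of $\R^3$, so $\eta(t)$ is an embedding. The Jacobian of this map and its reciprocal lie in $1+B^{3/2}_{2,1}$, and are multipliers of $H^1$. Composition with it is therefore bounded on $H^1$ and, by duality, on $H^{-1}$. Hence
\begin{equation}\label{comp}
\|\phi\circ\eta\|_{B^s}\lesssim\|\phi\|_{B^s_{2,1}(\R^3)} .
\end{equation}
For small $T$, chosen locally uniformly in $f$, the map $F_0\mapsto f\circ\eta(F_0)$ thus preserves the closed ball of radius $\delta$ in $L^1B^{1/2}$.

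The flow maps that occur are bounded in $B^{5/2}$ and uniformly Lipschitz in time with values in $B^{1/2}$. They form a precompact subset of $C([0,T];H^1)$. On this subset, $\eta\mapsto f\circ\eta\in L^1B^{1/2}$ is uniformly continuous. This is clear for smooth compactly supported $f$, and follows in general by density and (\ref{comp}).

Together with (\ref{lip}), this shows that $F_0\mapsto f\circ\eta(F_0)$ is continuous and compact. Schauder's theorem gives a fixed point, which is a solution of (\ref{nsl}). The regularity of $H(\eta)=\kappa$ is contained in $\|U\|_{1/2}<\infty$.

\subsection{Uniqueness}
Choose $s\in(-\frac12,\frac12]$ with $s+1<r$, so that $f\in L^1_tB^{s+1}_{2,1}$. Consider any solution and set $\kappa=H(\eta)$. Then $\kappa\in\W B^0_\Gamma$, and $\kappa\in L^1B^1_\Gamma$ by (\ref{nsl.c}). Also $\limsup_{T\to0}\|U-\bar U\|_{1/2}\le C\delta<\varepsilon$. Any two solutions with the same data therefore lie in $\mathcal C_T$ for small $T$.

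We have $[f\circ\eta]=\int_0^1\nabla f(\eta^2+\theta[\eta])\,d\theta\,[\eta]$. Since $B^{s+2}\subset B^{3/2}$, (\ref{comp}) and (\ref{product}) give
\begin{equation}\label{fdiff}
\|[f\circ\eta]\|_{L^1B^s}\lesssim\|f\|_{L^1(0,T;B^{s+1}_{2,1})}\big(\|[\eta_0]\|_{B^{s+2}}+\|[v]\|_{X^s}\big).
\end{equation}
For small $T$, (\ref{lip}) and (\ref{fdiff}) imply $[U]=0$. At the last time $t_0$ up to which the solutions agree, $(\eta(t_0),v(t_0))$ again satisfies the hypotheses of the theorem. The argument can be restarted there, and uniqueness follows.

Finally, suppose that the initial data converge. By (\ref{lip}) and (\ref{fdiff}), the flow maps converge in $C([0,T];H^1)$. Hence the forces $f\circ\eta$ converge in $L^1B^{1/2}$, and (\ref{lip}) with $s=\frac12$ gives convergence of the solutions. \qed

\section{Proof of Theorem \ref{sharp}}

We construct a flow that satisfies the divergence, kinematic and stress conditions exactly, and we define $f$ by the momentum equation. The initial velocity produces a large strain at one boundary point. This strain amplifies a tiny wrinkle into two ridges, which collide. In this section, $s$ is a time-like variable that measures the accumulated strain.

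\subsection{Immersed half-spaces}
A \emph{configuration} is a smooth immersion $\Phi:\{y_3\le0\}\to\R^3$ such that $\Phi-\Id$, all its derivatives, and $(\nabla\Phi)^{-1}$ are bounded. Fields on $\Phi$ are functions of $y$, but differential equations and normals refer to the image coordinates. Put
\[
\gamma(\Phi)=\inf_{y\ne y'}\frac{|\Phi(y)-\Phi(y')|}{|y-y'|}.
\]

\begin{lemma}\label{tools}
Let $\mathsf t$ and $G$ be smooth, compactly supported fields on the boundary of $\Phi$ and on $\Phi$, respectively. The following hold with constants depending only on the bounds for $\Phi$ and on $\nu$, $m$.

{\rm(i)} There are compactly supported $z,\pi$ such that $\dv z=0$ and, on the boundary, $z=0$ and $(\nu\Def z-\pi I)n=\mathsf t$. They satisfy $\|z\|_{H^m}+\|\pi\|_{H^m}\lesssim\|\mathsf t\|_{H^{m+1}}$.

{\rm(ii)} If $0<\gamma\le\min(1,\gamma(\Phi))$, there is $\tilde G\in C_c^\infty(\R^3)$ with $\tilde G\circ\Phi=G$, $\|\tilde G\|_{L^\infty}\lesssim\|G\|_{L^\infty}$, and
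\[
\|\tilde G\|_{B^{1/2}_{2,1}(\R^3)}\lesssim\log(2/\gamma)\,\|G\|_{H^1}.
\]

Both constructions depend smoothly on parameters.
\end{lemma}
\begin{proof}
(i) In a collar of the immersed boundary, take $z=\nu^{-1}\mathcal Z_0\mathsf t$ as in (\ref{curl}), and $\pi=-\chi(|d|/r_1)(\mathsf t\cdot n)\circ\varpi$.

(ii) Extend $\Phi$ and $G$ smoothly to $\{y_3<2r_1\}$, with $r_1$ small, so that $\Phi$ remains an immersion which is injective on balls of a fixed radius. If $\epsilon$ is a small multiple of $\gamma$, then $\Phi$ is injective on $\{y_3<2\epsilon\}$. Let $\tilde G$ be the transport of $\chi(y_3/\epsilon)G$ by $\Phi$.

The function $\chi(y_3/\epsilon)G$ is the sum of $\chi(y_3/r_1)G$ and $O(\log(2/\gamma))$ pieces supported in dyadic layers $y_3\simeq l$. Such a piece has $L^2$ norm $\lesssim l^{1/2}\|G\|_{H^1}$ and $H^1$ norm $\lesssim l^{-1/2}\|G\|_{H^1}$. Transport by $\Phi$, summing over the boundedly many preimages, preserves these bounds. It remains to use $\|\cdot\|_{B^{1/2}_{2,1}}^2\lesssim\|\cdot\|_{L^2}\|\cdot\|_{H^1}$ on each piece.
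\end{proof}

\subsection{A planar Stokes flow that touches itself}
Let $\zeta$ range over the closed lower half-plane, with $\xi=\re\zeta$. Fix a large number $L$, put $a_\pm=\pm L+i$, and let
\[
w(\zeta)=\zeta+\frac c{\zeta-a_+}+\frac{\bar c}{\zeta-a_-}.
\]
Then $w(-\bar\zeta)=-\overline{w(\zeta)}$. We determine $c\in\mathbb C$ from a real parameter $\tau\ge0$ by
\begin{equation}\label{moment}
\bar c\,w'(\bar a_+)=\bar c+\frac{|c|^2}4-\frac{\bar c^{\,2}}{4(L-i)^2}=\tau .
\end{equation}

\begin{lemma}\label{family}
There are $\tau_*>0$ and a smooth branch $c(\tau)$, $0\le\tau\le\tau_*$, with $c(0)=0$, such that the maps $w_\tau$ have the following properties. We have $\inf_{\tau,\zeta}|w_\tau'|>0$. The map $w_{\tau_*}$ is not injective. For some $c_0,m_0>0$,
\[
|w_\tau(\zeta)-w_\tau(\zeta')|\ge c_0(\tau_*-\tau)^{m_0}|\zeta-\zeta'| .
\]
\end{lemma}
\begin{proof}
Write $\bar c=be^{i\theta}$ with $0\le b\le3L$ and $|\theta|\le\pi/4$. The imaginary part of (\ref{moment}) reads
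\[
\sin\theta=\tfrac b4\im\big(e^{2i\theta}(L-i)^{-2}\big).
\]
For large $L$ this has a unique solution $\theta(b)$, which is smooth and satisfies $|\theta|+L|\theta'|=O(L^{-2})$. The real part then gives $d\tau/db=1+b/2+O(1/L)>0$. So $c$ is a smooth semialgebraic function of $\tau$, and $c=b+O(1/L)$.

Suppose $\re\zeta\ge0$ and put $Z=\zeta-a_+$, so that $\im Z\le-1$. Then $w'=1-b/Z^2+O(1/L)$. If $|Z|^2\ge2b$, then $|1-b/Z^2|\ge\frac12$. Otherwise,
\[
|1-b/Z^2|=\frac{|Z-\sqrt b|\,|Z+\sqrt b|}{|Z|^2}\ge\frac1{|Z|}\ge(6L)^{-1/2}.
\]
By symmetry, $|w'|$ is bounded below on the whole half-plane.

When $b=3L$ we have $\re w(L-1)=-L/2+O(1)<0$. Hence $\re w(\xi)=0$ for some $\xi>0$, and then $w(\xi)=w(-\xi)$.

The difference quotient of $w$ equals
\begin{equation}\label{quotient}
1-\frac c{(\zeta-a_+)(\zeta'-a_+)}-\frac{\bar c}{(\zeta-a_-)(\zeta'-a_-)},
\end{equation}
which tends to $1$ when either point tends to infinity. The infimum of its modulus is a continuous semialgebraic function of $\tau$. It equals $1$ at $\tau=0$ and vanishes when $b=3L$. Let $\tau_*$ be its first zero. There (\ref{quotient}) vanishes at some pair of points, which are distinct since $w'\ne0$. The lower bound is the \L ojasiewicz inequality for semialgebraic functions \cite{BCR}.
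\end{proof}

Write $w^*(\zeta)=\overline{w(\bar\zeta)}$, and similarly for other functions. Define
\[
\varphi=\tfrac12\tau\partial_\tau w-\tfrac14w,\qquad\psi=-\varphi^*-w^*\varphi'/w' .
\]
Then $-2\psi w'=(\tau\partial_\tau-1)(w^*w')$. In the lower half-plane, $w^*w'$ has only the simple poles $\bar a_\pm$. By (\ref{moment}) both residues equal $\tau$, so the operator $\tau\partial_\tau-1$ removes them. Thus $\psi$ is holomorphic there.

Use $z=w(\zeta)$ as the physical coordinate. Goursat's formulas
\[
\mathsf u=\varphi-z\,\overline{\varphi_z}-\bar\psi,\qquad\mathsf p=-4\re\varphi_z
\]
give a solution of $-\Delta\mathsf u+\nabla\mathsf p=0$, $\dv\mathsf u=0$. Its traction on the boundary is $2i$ times the arclength derivative of $\varphi+z\overline{\varphi_z}+\bar\psi$. This expression vanishes for real $\zeta$, by the definition of $\psi$. So the traction is zero, and $\mathsf u=2\varphi$ on the boundary.

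Put $V^0=\mathsf u+\bar z/2$ and $P^0=\mathsf p-1$, and let $\Lambda_0z=-\re z$. Since $\Lambda_0z+V^0=\mathsf u-z/2$, we obtain
\begin{equation}\label{planar}
-\Delta V^0+\nabla P^0=0,\qquad\dv V^0=0,
\end{equation}
and, on the boundary,
\begin{equation}\label{planarb}
\big(\Def(\Lambda_0z+V^0)-P^0I\big)n=0,\qquad V^0+i\im w=\tau\partial_\tau w .
\end{equation}
At infinity, $\varphi=-w/4+O(1/\zeta)$ and $\psi=w/2+O(1/\zeta)$. Hence $V^0=O(|\zeta|^{-1})$ and $P^0=O(|\zeta|^{-2})$. These bounds persist under $\partial_\tau$ and gain a power of $|\zeta|^{-1}$ with each spatial derivative. Both functions vanish when $\tau=0$.

We next truncate this flow at a large radius $\rho$. Fix $\beta\in C_c^\infty(2,3)$ with $\int\beta=\frac12$, and put
\[
W_\tau(\zeta)=\zeta+\chi(|\zeta|/\rho)\,(w_\tau(\zeta)-\zeta)+im_\tau\rho^{-1}\beta(|\zeta|/\rho).
\]
The real number $m_\tau$ is chosen so that the signed area $\int_\R\im W\,\partial_\xi\re W\,d\xi$ is zero. Since $\im w=O(\xi^{-2})$ on $\R$, $m_\tau$ and its $\tau$-derivatives are bounded. We have $W=w$ for $|\zeta|\le\rho$, and $W-w$ has Lipschitz constant $O(\rho^{-2})$. In view of (\ref{quotient}), the conclusions of Lemma \ref{family} hold for $W_\tau$, uniformly in large $\rho$.

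Consider the fluxes
\[
K^1(\xi)=\int_0^\xi\im\big[(\tau\partial_\tau W-i\im W)\overline{W_\xi}\big]d\xi',\qquad
K^2(\xi)=\int_0^\xi\im\big[\partial_\tau W\,\overline{W_\xi}\big]d\xi' .
\]
The integrands are even. Their integrals over $\R$ vanish because the signed area is identically zero. Thus $K^1$ and $K^2$ are supported in $|\xi|\le3\rho$, and $K^2$ is bounded uniformly in $\rho$.

Let $\Theta=O(\log(2+|\zeta|))$ be the stream function of $V^0$ with $\Theta(0)=0$, the sign being such that $\Theta|_\R$ measures outward flux. By (\ref{planarb}), $\Theta=K^1$ on $[-\rho,\rho]$. Let $V_\tau$ and $Z_\tau$ be the divergence-free fields on $W_\tau$ with stream functions
\[
\chi(|\zeta|/\rho)\Theta(\zeta)+\chi(-\im\zeta/\rho)\big[K^1(\xi)-\chi(|\xi|/\rho)\Theta(\xi)\big]
\quad\text{and}\quad
\chi(-\im\zeta)K^2(\xi),
\]
and let $P_\tau=\chi(|\zeta|/\rho)P^0$. These fields are supported in $|\zeta|\le4\rho$, and $V_0=P_0=0$. On the boundary they satisfy, exactly,
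\begin{equation}\label{kin}
(V_\tau+i\im W-\tau\partial_\tau W)\cdot n=0,\qquad(Z_\tau-\partial_\tau W)\cdot n=0 .
\end{equation}
They also satisfy the following bounds, as do all their derivatives in $(\tau,\zeta)$.
\begin{itemize}
\item[(a)] The functions $W-\zeta$, $V_\tau$ and $P_\tau$ have $L^2$ norms $O(\log\rho)$ on the half-plane and on its boundary. The corresponding norms of $Z_\tau$ are $O(\rho^{1/2})$.
\item[(b)] The defects $-\Delta V_\tau+\nabla P_\tau$ and $(\Def(\Lambda_0z+V_\tau)-P_\tau I)n$ vanish for $|\zeta|\le\rho$. Elsewhere they are $O(\rho^{-3}\log\rho)$ and $O(\rho^{-2}\log\rho)$, respectively. Their $L^2$ norms are therefore $O(\rho^{-3/2}\log\rho)$.
\end{itemize}
Indeed, for $|\zeta|\ge\rho$ the $j$th spatial derivatives of the first stream function are $O(\rho^{-j}\log\rho)$, and the slope of the boundary is $O(\rho^{-2})$. The field $Z_\tau$ is bounded and is supported in a strip of length $O(\rho)$ and width $2$.

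\subsection{A three-dimensional wrinkle}
Let $\Lambda=\operatorname{diag}(-1,1,0)$.

\begin{proposition}\label{wrinkle}
For small $\delta>0$ and $S=\log(\tau_*/\delta)$, there are configurations $\Phi_s$ and fields $V,P$, smooth in $s\in[0,S]$, with the following properties.
\begin{itemize}
\item[(i)] $\Phi_s-\Id$, $V$ and $P$ are supported in a fixed compact set, and vanish at $s=0$.
\item[(ii)] The field $U=\Lambda y+V$ is divergence-free, the boundary moves with normal velocity $U\cdot n$, and $(\Def U-PI)n=0$ there.
\item[(iii)] $\gamma(\Phi_s)\gtrsim\min(1,S-s)^{m_0}$, and $\Phi_S$ is not injective.
\item[(iv)] $G=-\Delta V+\nabla P$ has an extension $\tilde G$ to $\R^3$ with
\[
\int_0^S\|\tilde G\|_{\dot B^{1/2}_{2,1}}\,ds\lesssim\delta^{1/2}\log^2(1/\delta).
\]
\end{itemize}
\end{proposition}
\begin{proof}
We work in the coordinates $Y=e^sy$, replacing $V$ by $e^sV(e^{-s}Y)$ and $P$ by $P(e^{-s}Y)$. This preserves the stress condition, the quantity $\gamma$, and the norm in (iv). The boundary must now move with the velocity
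\begin{equation}\label{frame}
\Lambda Y+V+Y=(0,2Y_2,Y_3)+V .
\end{equation}
Take $\rho=1/\delta$ and set
\[
\tau(s,Y_2)=\delta e^s\,(1-\chi(s))\,\chi(e^{-2s}|Y_2|).
\]
Then $0\le\tau\le\tau_*e^{s-S}$ and $\tau(S,0)=\tau_*$. Also
\[
(\partial_s+2Y_2\partial_2)\tau=\tau+\omega,
\]
where $\omega$ and its derivatives are $O(\delta)$ and are supported in $\{1\le s\le2,\ |Y_2|\le2e^4\}$. The support of $\tau(s,\cdot)$ has length $O(\delta^{-2})$. The key fact is that stretching in $Y_2$ compensates for the growth of $\tau$:
\begin{equation}\label{slow}
\|\partial_2^j\tau(s,\cdot)\|_{L^2(\R)}\lesssim\delta e^s\,e^{-2js}\,e^s\le\delta\qquad(j\ge1).
\end{equation}

In each plane $Y_2=\text{const}$, with complex coordinate $Y_1+iY_3$, use the map $W_{\tau(s,Y_2)}$ and the fields
\[
V=V_\tau+\omega Z_\tau,\qquad P=P_\tau .
\]
This defines configurations $\Phi_s$ whose bounds are independent of $s$ and $\delta$. The field $V$ has no $Y_2$ component and is divergence-free. By (\ref{kin}), the boundary moves with the velocity (\ref{frame}). Property (iii) follows from Lemma \ref{family}, because $\Phi_s$ preserves $Y_2$ and is uniformly Lipschitz.

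We estimate $G=-\Delta V+\nabla P$ in $H^1$, and the traction $\mathsf t=(\Def U-PI)n$ in $H^4$ of the boundary. They consist of three kinds of terms.
\begin{itemize}
\item The planar defects vanish where $\tau=0$. By (b), they contribute $O(\delta^{-1}\rho^{-3/2}\log\rho)$.
\item The terms $\partial_2V_\tau$, $\partial_2^2V_\tau$ and $\partial_2P_\tau$, and those due to the tilt of the normal in the $Y_2$ direction, each contain a factor $\partial_2^j\tau$ with $j\ge1$. Each also contains a derivative of $W-\zeta$, $V_\tau$ or $P_\tau$, and the remaining factors are bounded. By (a) and (\ref{slow}), they contribute $O(\delta\log\rho)$.
\item The terms containing $\omega Z_\tau$ contribute $O(\delta\rho^{1/2})$.
\end{itemize}
The total is $O(\delta^{1/2}\log(1/\delta))$, uniformly in $s$.

Subtract from $(V,P)$ the pair given by Lemma \ref{tools}(i), with viscosity $1$. This removes $\mathsf t$, does not change the motion of the boundary, and preserves the bound on $G$. Finally, extend $G$ by Lemma \ref{tools}(ii). By (iii), the integral of the logarithmic factor over $[0,S]$ is $O(S)$, and (iv) follows.
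\end{proof}

\subsection{A large strain from a small velocity}

\begin{lemma}\label{strain}
Let $S,\varepsilon>0$ and $r>1$. There are $T_1>0$ and a smooth, compactly supported, divergence-free field $u^o$ on $[0,T_1]\times\R^3$ with the following properties. We have $u^o_3=0$, and $u^o$ is even in $x_3$. In a fixed ball around the origin, $u^o=\alpha(t)\Lambda x$, where $\alpha>0$ and $\int_0^{T_1}\alpha\,dt=S$. With $f^o=u^o_t+(u^o\cdot\nabla)u^o-\nu\Delta u^o$,
\[
\|u^o(0)\|_{\dot B^{1/2}_{2,r}}+\|f^o\|_{L^1(0,T_1;\dot B^{1/2}_{2,1})}<\varepsilon .
\]
\end{lemma}
\begin{proof}
For a large integer $J$, let
\[
g(t,x)=\frac{5\nu S}J\sum_{j=1}^J\frac{4^j}{(1+4^j\nu t)^{7/2}}\exp\Big(-\frac{4^j|x|^2}{4(1+4^j\nu t)}\Big),
\]
and put $u=(-\partial_2,\partial_1,0)(x_1x_2g)$. Then $u_t=\nu\Delta u$. The function $\alpha(t)=g(t,0)$ is positive and has integral $2S$ over $(0,\infty)$. Define $T_1$ by $\int_0^{T_1}\alpha\,dt=S$.

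The field $u(0)$ has the form $5\nu SJ^{-1}\sum_j2^ju_*(2^jx)$ with $u_*$ a Schwartz function. Hence $\|u(0)\|_{\dot B^{1/2}_{2,r}}\lesssim SJ^{1/r-1}$, and in particular $\|u(0)\|_{\dot H^{1/2}}\lesssim SJ^{-1/2}$. By the product law $\dot H^1\cdot\dot H^1\subset\dot B^{1/2}_{2,1}$ \cite{BCD} and Plancherel's theorem,
\[
\|(u\cdot\nabla)u\|_{L^1_t\dot B^{1/2}_{2,1}}\lesssim\|t^{-1/4}u\|_{L^2_t\dot H^1}\|t^{1/4}u\|_{L^2_t\dot H^2}\lesssim\|u(0)\|^2_{\dot H^{1/2}}\lesssim S^2/J .
\]
Fix $J$ so that these quantities are small, and replace $g$ by
\[
g_R=\chi(|x|/R)\,g-\chi(R|x|)\,(g-\alpha).
\]
The function $x_1x_2(g-\alpha)$ is smooth and vanishes to fourth order at the origin. Hence $x_1x_2g_R\to x_1x_2g$ in $C^1([0,T_1];H^4)$ as $R\to\infty$. For large $R$, take $u^o=(-\partial_2,\partial_1,0)(x_1x_2g_R)$.
\end{proof}

\subsection{End of the proof}

\noindent{\bf 1. The half-space with $\sigma=0$.}
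Choose $\delta$ so that the bound in Proposition \ref{wrinkle}(iv) is much smaller than $\varepsilon$. This fixes $S$. Take $u^o$ from Lemma \ref{strain}, with a constant much smaller than $\varepsilon$, and put $s(t)=\int_0^t\alpha\,dt'$.

Let $\ell>0$ be so small that the wrinkle, scaled by $\ell$, lies in the ball where $u^o$ is linear. On the configuration $\ell\Phi_{s(t)}(\cdot/\ell)$, set
\[
u=u^o+\alpha\ell\,V(s,x/\ell),\qquad p=\nu\alpha\,P(s,x/\ell).
\]
This field is divergence-free, transports the boundary, and has zero traction. Near the wrinkle this follows from Proposition \ref{wrinkle}(ii). Elsewhere it holds because $u^o_3=0$ and $u^o$ is even in $x_3$. Moreover, $u(0)=u^o(0)$.

The momentum equation holds with the force
\[
f^o+\nu\alpha\,\ell^{-1}G(s,x/\ell)+\ell\,G_1(t,x/\ell),\qquad
G_1=\partial_t(\alpha V)+\alpha^2\big((U\cdot\nabla)V+\Lambda V\big).
\]
By scale invariance, the extension of the second term has $L^1_t\dot B^{1/2}_{2,1}$ norm $\nu\int_0^S\|\tilde G\|_{\dot B^{1/2}_{2,1}}ds$. The field $G_1$ is smooth, compactly supported and independent of $\ell$. We extend it by Lemma \ref{tools}(ii), whose logarithmic loss is integrable in time. The third term then has norm $O(\ell^2)$. Fix $\ell$ small.

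We now have a smooth flow on $[0,T_1]$, supported in a ball $\mathcal B$. Its initial velocity and force are as small as we wish in the homogeneous norms. Its configuration is embedded for $t<T_1$ and is not injective at $t=T_1$.

\smallskip\noindent{\bf 2. The domain $\Omega_0$ with $\sigma>0$.}
After a rigid motion, $\Omega_0$ is given near $0$ by $x_3<\mathsf h(x_1,x_2)$, where $\mathsf h(0)=0$ and $\nabla\mathsf h(0)=0$. Choose $p_0\in C_c^\infty(\R^3)$ with $p_0=-\sigma H$ on $\partial\Omega_0$.

For small $\mu$, consider the rescaled domain $\mu^{-1}\Omega_0$, on which the surface tension is $\mu\sigma$. On the ball $2\mathcal B$, the map
\[
\Sigma_\mu(x)=x+\mu^{-1}\mathsf h(\mu x_1,\mu x_2)e_3
\]
preserves volume, takes the half-space to this domain, and tends to $\Id$ in $C^\infty$ as $\mu\to0$.

Insert the image under $\Sigma_\mu$ of the flow from Step 1, leaving the rest of the fluid at rest. Thus the velocity is $(\nabla\Sigma_\mu\,u)\circ\Sigma_\mu^{-1}$, and we take the pressure to be $p\circ\Sigma_\mu^{-1}+\mu^2p_0(\mu x)$. The divergence and kinematic conditions remain exact.

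The defect in the stress condition, including the term $\mu\sigma Hn$, is supported in $2\mathcal B$. It tends to zero in $C^\infty$, in space and time, as $\mu\to0$. Remove it by Lemma \ref{tools}(i). The resulting force is the sum of three terms:
\begin{itemize}
\item the force from Step 1, composed with $\Sigma_\mu^{-1}$;
\item the gradient of $\mu^2p_0(\mu x)$, whose $L^1_t\dot B^{1/2}_{2,1}$ norm is $O(\mu^2)$;
\item a compactly supported field on the configuration which tends to zero in $C^\infty$.
\end{itemize}
By Lemma \ref{tools}(ii), the last term has an extension whose norm tends to zero. The initial velocity changes by a term that tends to zero in $C^\infty$.

Finally, scale back by (\ref{scaling}) with $\lambda=\mu$. The homogeneous critical norms are unchanged, while the $L^2$ norm of $u_0$ and the $L^1_tL^2$ norm of $f$ tend to zero with $\mu$. For small $\mu$, the required bound holds and $T=\mu^2T_1<\varepsilon$.

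The Lagrangian flow $\eta$ of this velocity is smooth on $[0,T]\times\overline\Omega_0$. It is an embedding for $t<T$ and a non-injective immersion at $t=T$. A double point cannot involve an interior point, since it would then persist at slightly earlier times. For $T'<T$, the force is smooth and compactly supported on $[0,T']$, so Theorem \ref{main} shows that this is the only solution there. By continuity in time, a solution on $[0,T]$ would have the same map $\eta(T)$, which is not an embedding. \qed

\end{document}
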